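# A characterization of the multifractal spectra of functions and measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which functions are multifractal spectra of continuous functions on $\mathbb R^d$, and which are spectra of measures. We do the same for homogeneous spectra, for joint spectra of several functions, and for spectra defined by exact local dimensions. This answers questions of Buczolich and Seuret. We also determine all pairs formed by the multifractal spectrum and the $L^q$-spectrum of a measure, that is, all the ways in which the multifractal formalism can hold or fail. The prescription of the $L^q$-spectrum adapts the duplication used by Esser and Vedel for lacunary wavelet series.

## 1. Introduction

### 1.1 The problem

Fix $d\ge1$. Write $\dim$ for Hausdorff dimension, with $\dim\emptyset=-\infty$. Balls $B(x,r)$ are closed.

Let $f:\mathbb R^d\to\mathbb R$ be locally bounded. Its Hölder exponent $h_f(x)\in[0,\infty]$ is the supremum of the $b>0$ such that $f(y)-p(y-x)=O(|y-x|^b)$ near $x$, for some polynomial $p$ of degree at most $b$ (with $\sup\emptyset=0$). For a tuple $f=(f_1,\dots,f_m)$ put $h_f=(h_{f_1},\dots,h_{f_m})$. The *spectrum* of $f$ is
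$$\sigma_f(h)=\dim\{x:h_f(x)=h\},\qquad h\in[0,\infty]^m .$$

A *measure* is a nonzero, finite, compactly supported Borel measure. For $x\in\operatorname{supp}\mu$ and $h\in[0,\infty]$ put
$$h_\mu(x)=\liminf_{r\to0}\frac{\log\mu(B(x,r))}{\log r},\qquad \sigma_\mu(h)=\dim\{x\in\operatorname{supp}\mu:h_\mu(x)=h\}.$$
When the lower limit is a limit, it is called the *local dimension*. Keeping only such points defines the spectrum $\sigma^{\lim}_\mu$.

A function or tuple is *homogeneous* if every level set of its exponent keeps its dimension when intersected with any nonempty open set. For a measure, the same is required for open sets meeting the support.

Buczolich and Seuret [BuS, Questions 2, 3 and 5] asked for the most general form of the spectrum of a function or of a measure, including exponents larger than $1$ and higher dimensions. Characterizing spectra and homogeneous spectra are also the first two problems of Seuret's survey [Se, §1].

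### 1.2 Previous results

Write $\operatorname{dom}\sigma=\{\sigma\ge0\}$. To our knowledge, the best earlier results are the following sufficient conditions.

- Jaffard [J1] realized countable suprema of step functions as spectra of continuous functions, on finite exponents.
- Buczolich and Seuret [BuS] realized such suprema by measures on $[0,1]$, for exponents at most $1$, assuming $\sigma(h)\le h$ and adding the value $\sigma(1)=1$. They gave homogeneous versions for measures and functions. They also proved that a non-atomic homogeneous measure with support $[0,1]$ satisfies $\operatorname{dom}\sigma_\mu\cap[0,1]=[\alpha,1]$ for some $\alpha$.
- Barral [Ba] realized, by a homogeneous measure on $\mathbb R^d$, every upper semicontinuous $\sigma\le\min(h,d)$ with closed domain and a fixed point. He notes that his method prescribes $\sigma_\mu^{\lim}$ only when $\sigma$ is concave or its domain consists of fixed points. He also realized every possible $L^q$-spectrum by a measure obeying the multifractal formalism.
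- Barral and Seuret [BS] obtained fully supported measures with prescribed concave spectra.

In all these classes the sets $\{\sigma>s\}$ are $F_\sigma$.

### 1.3 New results

Below, $\sigma$ always takes values in $\{-\infty\}\cup[0,d]$. A set is *analytic* if it is a continuous image of a Borel subset of a Polish space. We use three conditions, where $J\subset[0,d]$ is a closed interval.

- **(A)** The set $\{\sigma>s\}$ is analytic for every real $s$.
- **(B)** $\sigma(h)\le h$ for every $h$.
- **(C$_J$)** Either $\sigma(h)=h$ for some $h\in J$, or $J\cap\operatorname{dom}\sigma$ is uncountable.

Every Borel function satisfies (A).

**Theorem 1 (functions).** *Let $\sigma$ be defined on $[0,\infty]^m$.*

*(a) It is the spectrum of an $m$-tuple of locally bounded functions if and only if (A) holds and either $\sigma$ takes the value $d$ or $\operatorname{dom}\sigma$ is uncountable.*

*(b) It is the spectrum of a homogeneous tuple if and only if, in addition, $\operatorname{dom}\sigma$ has a least element for the coordinatewise order.*

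*In both cases the functions can be taken continuous.*

If $m=1$ and only finite exponents are prescribed, we may set $\sigma(\infty)=d$. Then (A) alone characterizes spectra.

**Theorem 2 (measures).** *Let $\sigma$ be defined on $[0,\infty]$.*

*(a) $\sigma=\sigma_\mu$ for some measure $\mu$ if and only if (A), (B) and (C$_{[0,d]}$) hold. One can choose $\mu$ to have a local dimension at every point of its support.*

*(b) $\sigma=\sigma_\mu$ for some homogeneous measure if and only if, in addition, $\operatorname{dom}\sigma$ has a least element.*

*(c) $\sigma=\sigma^{\lim}_\mu$ for some measure if and only if (A) and (B) hold. One can choose $\mu$ to be homogeneous for the level sets defining $\sigma_\mu^{\lim}$.*

For example, the function equal to $0$ on the irrationals of $[1/3,1/2]$ and to $-\infty$ elsewhere is the spectrum of a measure. Some spectra are not Borel functions.

The $L^q$-spectrum of $\mu$ is
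$$\tau_\mu(q)=\liminf_{r\to0}\frac{\log\sup\sum_i\mu(B(x_i,r))^q}{\log r},$$
the supremum being over families of disjoint balls centred in $\operatorname{supp}\mu$.

Let $\tau:\mathbb R\to\mathbb R\cup\{-\infty\}$ be finite exactly on $\mathbb R$ or exactly on $[0,\infty)$. For $0\le h<\infty$ put
$$\tau^*(h)=\inf\{qh-\tau(q):\tau(q)>-\infty\}.$$
Put $\tau^*(\infty)=-\infty$ in the first case and $\tau^*(\infty)=-\tau(0)$ in the second. Call $\tau$ *admissible* if it is concave and nondecreasing, $\tau(1)=0$, $\tau(0)\ge-d$, and $\tau^*$ takes values in $\{-\infty\}\cup[0,d]$.

**Theorem 3 (joint prescription).** *There is a measure with $\sigma_\mu=\sigma$ and $\tau_\mu=\tau$ if and only if $\tau$ is admissible, $\sigma\le\tau^*$, and $\sigma$ satisfies (A) and (C$_J$) for $J=[\tau'(1^+),\tau'(1^-)]$. One can choose $\mu$ to have a local dimension at every point of its support.*

The existence statement in the case $\sigma=\tau^*$ is due to Barral.

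**Theorem 4 (full support).** *Let $\sigma$ be defined on $[0,\infty]$, with $\sigma(d)=d$.*

*(a) It is the spectrum of a measure with support $[0,1]^d$ if and only if (A) and (B) hold.*

*(b) It is the spectrum of a homogeneous measure with support $[0,1]^d$ if and only if, in addition, $\operatorname{dom}\sigma\cap[0,d]=[\alpha,d]$ for some $\alpha$.*

By Lebesgue differentiation, a measure with support $[0,1]^d$ has $\sigma_\mu(d)=d$ if it is not singular, or if it has no exponent above $d$. So Theorem 4 covers the setting of the prescription theorems of [BuS]. We do not characterize fully supported spectra with $\sigma(d)<d$.

### 1.4 Method

Esser and Vedel [EV] place wavelet coefficients of scale $j$ on an approximation of a Cantor set that is much coarser than $2^{-j}$. The coefficients are thereby duplicated on intervals that the Cantor construction later removes. These duplicates affect the exponents on the Cantor set and the large deviation counts, but create no singularities outside it.

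Our construction of measures resembles this mechanism, and its last step adapts the effect on the large deviation counts. We first build a Cantor set $K$ that reads a label $(h,s)$ on a slow clock and branches at rate $s$ (§4). All the mass is then put on duplicates of one measure, placed in the removed pieces (§6). Their weights impose the exponent $h$ on $K$, for any $h\ge s$. Finally, duplication that lasts only finitely long on each branch adjusts $\tau_\mu$ without changing $\sigma_\mu$ (§7).

## 2. Known facts and necessary conditions

We use the following results.

**(F1)** [Fa, Chapter 2] If $h_\mu\le t$ on $E\subset\operatorname{supp}\mu$, then $\dim E\le t$. If $h_\mu\ge t$ on a Borel set $E$ with $\mu(E)>0$, then $\dim E\ge t$.

**(F2)** [Ke] A nonempty analytic set is a continuous image of $\mathbb N^{\mathbb N}$. An uncountable analytic set contains a homeomorphic copy of $\{0,1\}^{\mathbb N}$. Analytic sets are stable under countable unions, countable intersections and Borel images.

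**(F3)** [Ba, §1], [Ng] For every measure, $\tau_\mu$ is admissible and $\sigma_\mu\le\tau_\mu^*$ on $[0,\infty]$. Moreover, for $\mu$-almost every $x$,
$$h_\mu(x)\in[\tau_\mu'(1^+),\tau_\mu'(1^-)]\subset[0,d].$$

**(F4)** (Jaffard [J2], as stated in [Se, §2]; see also [DLM].) If $H:\mathbb R^d\to[0,\infty]$ is a lower limit of a sequence of continuous functions, then $H=h_f$ for some continuous $f$.

The next two lemmas use standard arguments.

**Lemma 2.1.** *If $H$ is a Borel map from a Borel subset of $\mathbb R^d$ to $[0,\infty]^m$, then $h\mapsto\dim H^{-1}(h)$ satisfies (A).*

*Proof.* For $s<0$ the set in (A) is the range of $H$, which is analytic.

Let $s\ge0$. Let $\mathcal F_s$ consist of the probability measures $\lambda$ for which, for some integer $k$ and rational $t>s$, every open ball of radius $r$ has mass at most $kr^t$. This set is $F_\sigma$ in the weak topology. By Frostman's lemma [Ma, Theorem 8.8], $\dim H^{-1}(h)>s$ if and only if $\lambda(H^{-1}(h))=1$ for some $\lambda\in\mathcal F_s$. The map $(h,\lambda)\mapsto\lambda(H^{-1}(h))$ is Borel [Ke, 17.25]. So the set in (A) is a projection of a Borel set. ∎

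**Lemma 2.2.** *For $a\ge0$, the sets $\{h_f>a\}$ (for a single function $f$) and $\{h_\mu>a\}$ are $F_\sigma$.*

*Proof.* Fix a rational $b>a$ and an integer $k\ge1$. Consider the points $x$ for which some polynomial $p$, of degree at most $b$ and with coefficients bounded by $k$, satisfies
$$|f(y)-p(y-x)|\le k|y-x|^b\quad\text{for }|y-x|<1/k .$$
They form a closed set, by compactness of the set of polynomials. The union over $b$ and $k$ is $\{h_f>a\}$.

For $\mu$, use the closed sets of $x\in\operatorname{supp}\mu$ such that every open ball with centre $x$ and radius $r<1/k$ has mass at most $r^b$. ∎

**Necessity in Theorems 1–3.** Condition (A) follows from Lemma 2.1, and (B) from (F1).

If $\operatorname{dom}\sigma_f$ is countable, some level set has positive Lebesgue measure, so $\sigma_f$ takes the value $d$.

Let $J$ contain $[\tau_\mu'(1^+),\tau_\mu'(1^-)]$, and suppose $J\cap\operatorname{dom}\sigma_\mu$ is countable. By (F3), $\mu\{h_\mu=h\}>0$ for some $h\in J$, and (F1) gives $\sigma_\mu(h)=h$. This proves (C$_J$). The other conditions of Theorem 3 are in (F3).

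Let $f$ be homogeneous and put $\alpha_i=\inf h_{f_i}$. Each set $\{h_{f_i}\le\alpha_i+1/k\}$ is dense by homogeneity and $G_\delta$ by Lemma 2.2. By Baire's theorem these sets have a common point, where $h_f=(\alpha_1,\dots,\alpha_m)$. This is the least element of the domain. For a homogeneous measure, apply the same argument in $\operatorname{supp}\mu$. ∎

## 3. Reduction to the binary tree

Let $X$ be the space of binary sequences $x=x_1x_2\cdots$. The distance between two sequences is $2^{-n}$, where $n$ is the length of their longest common prefix. Write $x|n$ for the prefix of length $n$, $[w]$ for the cylinder of a word $w$, and $v\prec w$ if $v$ is a proper prefix of $w$. If $\kappa$ is a measure on $X$, then $w\kappa$ is its image under $x\mapsto wx$.

On $X$, local exponents are computed from $-\frac1n\log_2\mu[x|n]$, and
$$\tau_\mu(q)=\liminf_{n\to\infty}-\frac1n\log_2Z_n(\mu,q),\qquad Z_n(\mu,q)=\sum_{|w|=n,\ \mu[w]>0}\mu[w]^q .$$

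**Lemma 3.1.** *There is a homeomorphism $\pi$ from $X$ onto a Lebesgue-null compact subset of $[0,1]^d$ that multiplies Hausdorff dimensions, lower and upper local dimensions, and $L^q$-spectra by $d$.*

*Proof.* Let $\ell_j=2^{-j}/(j+1)$ and $\psi(z)=\sum_{j\ge1}z_j(\ell_{j-1}-\ell_j)$. Define
$$\pi(x)=\big(\psi(x_ix_{i+d}x_{i+2d}\cdots)\big)_{1\le i\le d}.$$
The image is null because $2^j\ell_j\to0$. Suppose the longest common prefix of $x$ and $y$ has length $n$, and put $j=\lfloor n/d\rfloor$. Then
$$2^{-j}(j+2)^{-2}\le\ell_j-2\ell_{j+1}\le|\pi x-\pi y|\le\sqrt d\,2^{-j}.$$
So for small $r$ there are integers $n^-(r)\le n^+(r)$, both asymptotic to $d\log_2(1/r)$, such that
$$\begin{aligned}|\pi x-\pi y|\le2r&\implies x|n^-=y|n^-,\\ x|n^+=y|n^+&\implies|\pi x-\pi y|\le r.\end{aligned}\tag{3.1}$$
These estimates give the claims on Hausdorff and local dimensions.

Let $\Pi_r(q)$ be the supremum in the definition of the $L^q$-spectrum of the image of $\mu$. In a disjoint family of balls, each cylinder of length $n^+$ contains at most one centre. Conversely, choosing one centre in each charged cylinder of length $n^-$ gives disjoint balls. We may choose that centre in the heaviest subcylinder of length $n^+$. With $g=n^+-n^-=o(\log(1/r))$ we get
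$$Z_{n^-}\le\Pi_r\le Z_{n^+}\quad(q<0),\qquad 2^{-qg}Z_{n^-}\le\Pi_r\le2^gZ_{n^-}\quad(q\ge0).$$
For fixed $q$, the sequence $Z_n$ is monotone. Every large $n$ lies between two values of $n^-$ (or of $n^+$) whose ratio tends to $1$. So the lower limit defining $\tau_\mu$ can be taken along $n^\pm(r)$, which proves the last claim. ∎

To prove Theorems 2 and 3 it therefore suffices to work on $X$ with $d=1$, after replacing $\sigma(h)$ by $\sigma(dh)/d$ and $\tau$ by $\tau/d$.

## 4. A Cantor set with prescribed fibre dimensions

### 4.1 Trees with a given branching rate

Let a *rate* $s_w\in[0,1]$ be given for every word $w$, and put $S(w)=\sum_{v\prec w}s_v$. Define a tree $T$ containing the empty word. If $w\in T$, then $w0\in T$, and $w1\in T$ exactly when $w$ *branches*. The rules are as follows.

1. If $|w|=k^2-1$ for some $k\ge1$, then $w$ branches.
2. If $|w|=k^2$ for some $k\ge1$, then $w$ does not branch.
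3. Otherwise, $w$ branches if and only if $\lfloor S(w)+s_w\rfloor>\lfloor S(w)\rfloor$.

Let $b(w)$ be the number of branching proper prefixes of $w\in T$. Exactly $\lfloor S(w)\rfloor$ proper prefixes satisfy the inequality in rule 3. Each of rules 1 and 2 applies to at most $\sqrt{|w|}$ proper prefixes. Hence
$$|b(w)-S(w)|\le2\sqrt{|w|}.\tag{4.1}$$

Let $K\subset X$ be the set of infinite branches of $T$. It is compact, and nowhere dense by rule 2. The *natural measure* $\nu$ is the probability measure with support $K$ given by $\nu[w]=2^{-b(w)}$ for $w\in T$. By (4.1) and Cesàro summation,
$$\text{if }x\in K\text{ and }s_{x|n}\to s,\text{ then }\nu\text{ has local dimension }s\text{ at }x.\tag{4.2}$$

### 4.2 Coding a spectrum

Let $P=[0,\infty]^m$, and let $\sigma:P\to\{-\infty\}\cup[0,1]$ satisfy (A) and have nonempty domain. The set
$$W=\{(h,s)\in P\times[0,1]:s\le\sigma(h)\}=\bigcap_{t\in\mathbb Q}\big(\{s\le t\}\cup\{\sigma(h)>t\}\big)$$
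is analytic. A *coding of $\sigma$* is a map $\Lambda$ from words to $P\times[0,1]$ such that $\Lambda(y|n)$ converges for every $y\in X$, and the set of these limits is exactly $W$.

Representing an analytic set by limits along branches is a known device. Balka, Elekes and Kiss use it to prescribe dimensions of microsets [BEK, Lemma 3.8].

**Lemma 4.1.** *There is a coding with values in $W$.*

*Proof.* Let $\mathbb N$ include $0$, and let $\Phi:\mathbb N^{\mathbb N}\to W$ be a continuous surjection. Write a word as $u=0^{a_1}1\cdots0^{a_k}1\,0^j$ with $k\ge0$, and put $a(u)=(a_1,\dots,a_k,0,0,\dots)$. For every $y\in X$ the sequence $a(y|n)$ converges in $\mathbb N^{\mathbb N}$. Every element of $\mathbb N^{\mathbb N}$ is such a limit. Take $\Lambda=\Phi\circ a$. ∎

The *code* of a finite or infinite word $w$ is $c(w)=w_1w_4w_9\cdots$. Thus only $\lfloor\sqrt n\rfloor$ code digits have been read at level $n$. Given a coding $\Lambda$, label each word by
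$$(h_w,s_w)=\Lambda(c(w)),$$
and build $T$, $K$ and $\nu$ from the rates $s_w$. Along any $x\in K$ the labels converge to a point $(\eta(x),s(x))\in W$. The map $\eta:K\to P$ is a pointwise limit of continuous maps.

**Proposition 4.2.** *For every $h\in P$, $\dim\{x\in K:\eta(x)=h\}=\sigma(h)$.*

*Proof.* If $h\notin\operatorname{dom}\sigma$, the set is empty. Otherwise, by (4.2), $\nu$ has local dimension $s(x)\le\sigma(h)$ at each of its points. So (F1) gives the upper bound.

For the lower bound, choose $y$ with $\Lambda(y|n)\to(h,\sigma(h))$. By rule 1 the code digits can be chosen freely, so $K_y=\{x\in K:c(x)=y\}$ is nonempty. We have $\eta=h$ on $K_y$. Splitting mass equally at the branchings given by rule 3 defines a probability measure on $K_y$. It gives mass $2^{-b(x|n)+\lfloor\sqrt n\rfloor}$ to $[x|n]$ for $x\in K_y$. Its local dimension is therefore $\sigma(h)$ everywhere on $K_y$, and (F1) applies. ∎

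## 5. Functions

We need a classical topological fact, whose proof we include.

**Lemma 5.1.** *Let $H:\mathbb R^d\to[0,\infty]$. If $\{H>a\}$ is $F_\sigma$ for all $a\ge0$, then $H$ is a lower limit of a sequence of continuous functions.*

*Proof.* The function $H$ is the supremum of countably many functions $a\mathbf 1_F$, with $a\geq 0$ rational and $F$ closed. So it is the increasing limit of upper semicontinuous functions $u_k$, each taking finitely many finite values.

For each $k$ and each value $a$ of $u_k$, the set $U=\{u_k\le a\}$ is open. On $U$ put $\rho(x)=1/\operatorname{dist}(x,U^c)$, with $\rho=0$ if $U=\mathbb R^d$. For $i\ge0$ let $\chi_i=\max(0,\min(1,2-|\rho-i|))$ on $U$, and $\chi_i=0$ elsewhere. The functions
$$g_{k,a,i}=a+(i+\max u_k)(1-\chi_i)$$
are continuous, are at least $u_k$, and tend pointwise to $\infty$ as $i\to\infty$. For each $k$ and $x$, one of them equals $u_k(x)$ at $x$.

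So infinitely many of the $g_{k,a,i}(x)$ are at most $H(x)$, and for $b<H(x)$ only finitely many are at most $b$. Any enumeration of these functions has lower limit $H$. ∎

**Scattered copies.** The following construction is used here and in §9. Let $Y\subset\mathbb R^d$ be compact and nowhere dense, and let $\Omega$ be open, with a base $(O_k)$ of nonempty open sets. Inductively choose an open ball $B_k\subset O_k$ of radius $\rho_k\le2^{-k}$, disjoint from $Y_1,\dots,Y_{k-1}$. Then choose a homothetic copy $Y_k$ of $Y$ inside the concentric ball of radius $\rho_k/2$. Put
$$N=\bigcup_kY_k,\qquad G=\limsup_kB_k .$$
Then $\dim G\le0$ and $G\cap N=\emptyset$. Every nonempty open subset of $\Omega$ contains some $Y_k$. Also, the set
$$\mathbb R^d\setminus(N\cup G)=\bigcup_n\Big(\mathbb R^d\setminus\Big(\bigcup_{k\le n}Y_k\cup\bigcup_{k>n}B_k\Big)\Big)$$
is $F_\sigma$.

**Sufficiency in Theorem 1.** Call a map *tame* if preimages of open sets are $F_\sigma$. Pointwise limits of continuous maps into $P$ are tame. Apply Proposition 4.2 to $\sigma/d$. On $Y=\pi(K)$ we obtain a tame map $H_0=\eta\circ\pi^{-1}$ with $\dim H_0^{-1}(h)=\sigma(h)$ for all $h$.

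There is also a tame map $\Gamma:\mathbb R^d\to\operatorname{dom}\sigma$ with $\dim\Gamma^{-1}(h)\le\sigma(h)$ for all $h$. If $\sigma(h_0)=d$, take $\Gamma\equiv h_0$. If the domain is uncountable, take a continuous injection $\varphi:X\to\operatorname{dom}\sigma$ and a countable base $(V_j)$ of $\mathbb R^d$, and put
$$\Gamma(x)=\varphi\big((\mathbf 1_{V_j}(x))_{j\ge1}\big).$$
This map is injective. It is tame because finite intersections of open and closed sets are $F_\sigma$.

For (a), let $H=H_0$ on $Y$ and $H=\Gamma$ elsewhere. Then $H$ is tame and its fibre over $h$ has dimension $\sigma(h)$. Apply Lemma 5.1 and (F4) to each coordinate of $H$.

For (b), let $\alpha$ be the least element of the domain, and take scattered copies of $Y$ in $\Omega=\mathbb R^d$. Let $H$ be the corresponding copy of $H_0$ on each $Y_k$, let $H=\alpha$ on $G$, and let $H=\Gamma$ elsewhere. By countable stability of dimension, and since $\sigma(\alpha)\ge0$, the fibre over $h$ has dimension $\sigma(h)$ in every nonempty open set.

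Consider a coordinate $H^{(i)}$. If $a<\alpha_i$, then $\{H^{(i)}>a\}=\mathbb R^d$. If $a\ge\alpha_i$, this set misses $G$ and is a countable union of $F_\sigma$ sets. Lemma 5.1 and (F4) again finish the proof. ∎

## 6. Measures: duplicates in the removed pieces

In §§6–8 we work on $X$, with $P=[0,\infty]$ and $d=1$.

### 6.1 The duplication construction

Let $\sigma$ satisfy (A) and (B) and have nonempty domain. Let $\Lambda$ be a coding of $\sigma$ all of whose values $(h,s)$ satisfy $s\le h$. The coding of Lemma 4.1 is one. With the notation of §4.2, put
$$M(w)=\sum_{v\prec w}\min(h_v,|v|+1),\qquad\theta(w)=2^{S(w)-M(w)} .$$
Then $\theta\le1$, and $\theta$ is nonincreasing along branches.

If $w\in T$ has length $k^2$ with $k\ge1$, rule 2 removes the cylinder $[w1]$. We put a duplicate of a fixed probability measure $\kappa$ there:
$$\mu=\sum_{k\ge1}\ \sum_{w\in T,\ |w|=k^2}\omega(w)\,(w1)\kappa,\qquad\omega(w)=2^{-k}\nu[w]\theta(w).\tag{6.1}$$
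The total mass is at most $1$. By (4.1),
$$2^{-M(w)-3k}\le\omega(w)\le2^{-M(w)+k}.\tag{6.2}$$

**Proposition 6.1.** *The support of $\mu$ is the disjoint union of $K$ and the supports of the duplicates. On each cylinder $[w1]$ in (6.1), $\mu$ is a multiple of $(w1)\kappa$. At every $x\in K$, $\mu$ has local dimension $\eta(x)$.*

*Proof.* The complement of $K$ is the disjoint union of the cylinders $[w1]$, over non-branching $w\in T$. Each carries one duplicate or no mass.

Let $v\in T$ have length $n\ge1$. A cylinder $[w1]$ in (6.1) meets $[v]$ only if $w$ extends or equals $v$. In that case $\theta(w)\le\theta(v)$. Summing over $w$ and $k$ gives $\mu[v]\le\nu[v]\theta(v)$.

Now let $k=\lceil\sqrt n\rceil$, and let $w\in T$ be any word of length $k^2$ beginning with $v$. Then $\mu[v]\ge\omega(w)$. Therefore
$$2^{-M(w)-3k}\le\mu[v]\le2^{-M(v)+2\sqrt n}.\tag{6.3}$$
In particular $K\subset\operatorname{supp}\mu$. For $x\in K$ we have $M(x|n)/n\to\eta(x)$, also when $\eta(x)=\infty$. Apply (6.3) with $v=x|n$ and $w=x|k^2$, and use $k^2/n\to1$. ∎

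Propositions 4.2 and 6.1 give
$$\sigma_\mu=\max(\sigma,\sigma_\kappa),\qquad\sigma_\mu^{\lim}=\max(\sigma,\sigma^{\lim}_\kappa).\tag{6.4}$$

### 6.2 Choosing the duplicated measure

**Lemma 6.2.** *Assume (A) and (C$_J$). There is a probability measure $\kappa$ with nowhere dense support, with a local dimension at every point of its support, and with $\sigma_\kappa\le\sigma$. Moreover, every word $u$ with $\kappa[u]>0$ satisfies*
$$\big|\log_2\kappa[u]+t|u|\big|\le2\sqrt{|u|}\tag{6.5}$$
*for some $t$ in the convex hull of $J\cap\operatorname{dom}\sigma$.*

*Proof.* By (C$_J$) and (F2), there is a continuous map $\varphi:X\to J\cap\operatorname{dom}\sigma$ that is either injective or constantly equal to a fixed point $D$ of $\sigma$. Let $\kappa$ be the natural measure of §4.1 for the rates $s_w=\varphi(w000\cdots)$.

By (4.2), $\kappa$ has local dimension $\varphi(x)$ at each $x$ in its support. If $\varphi$ is injective, each nonempty level set is a single point and corresponds to an exponent in $\operatorname{dom}\sigma$. If $\varphi\equiv D$, the only level set has dimension $D=\sigma(D)$, by (F1). In both cases $\sigma_\kappa\le\sigma$. Finally, (6.5) is (4.1). ∎

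**Sufficiency in Theorem 2(a).** Use Lemma 4.1, and Lemma 6.2 with $J=[0,1]$, in (6.1). The result follows from Proposition 6.1 and (6.4). ∎

We record two properties of this measure for later use. Its support is nowhere dense, being closed and a countable union of nowhere dense sets. Also, with $\alpha=\inf\operatorname{dom}\sigma\le1$,
$$\mu[u]\le2^{-\alpha|u|+4\sqrt{|u|}}\quad\text{for every word }u.\tag{6.6}$$
Indeed, all labels lie in $W$, so $M(w)\ge\alpha|w|$. For $u\in T$, use (6.3). For $u=w1u'$ with $w$ as in (6.1), use (6.5) and the bound $\omega(w)\le\frac12\nu[w]\theta(w)\le2^{-\alpha(|w|+1)+2\sqrt{|w|}}$.

## 7. Prescribing the $L^q$-spectrum

We prove sufficiency in Theorem 3. Let
$$\Delta=\{(h,s)\in[0,\infty]\times[0,1]:s\le\tau^*(h)\}.$$
Then $W\subset\Delta$. Since $\tau(1)=0$, we also have $\Delta\subset\{s\le h\}$.

Take a countable dense subset of $\Delta\cap\{h<\infty\}$. If $\tau$ is finite only on $[0,\infty)$, add the point $(\infty,-\tau(0))$. Let $(p_i)_{i\ge1}$ list these points, each infinitely often.

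Modify the coding of Lemma 4.1 by setting
$$\Lambda(u)=p_i\quad\text{whenever }u\text{ begins with }0^{i-1}1\text{ and }|u|\le i^3 .$$
Only finitely many values change along each infinite sequence. So $\Lambda$ is still a coding of $\sigma$, and its values lie in $\Delta$.

Define $\mu$ by (6.1), with $\kappa$ from Lemma 6.2 for $J=[\tau'(1^+),\tau'(1^-)]$. Then $\sigma_\mu=\sigma$, and the local dimension exists everywhere on the support. It remains to show $\tau_\mu=\tau$.

**Proof that $\tau_\mu\ge\tau$.** Fix $q$ with $\tau(q)$ finite. Constants below depend only on $q$ and $\tau$. We claim that for all sufficiently long $v$,
$$s_v-q\min(h_v,|v|+1)\le-\tau(q).$$
If $h_v\le|v|+1$, this follows from the definition of $\Delta$. Suppose instead that $h_v>|v|+1$.

- If $q>0$, the left side is at most $1-q(|v|+1)$, which tends to $-\infty$.
- If $q=0$, the inequality follows from $\tau^*\le-\tau(0)$.
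- If $q<0$, then $\tau$ is finite on $\mathbb R$, so $h\le-\tau(-1)$ on $\Delta$. This case therefore does not occur for long $v$.

Summing along a word gives $S(v)-qM(v)\le-|v|\tau(q)+O(1)$. By (4.1),
$$\sum_{v\in T,\,|v|=n}2^{-qM(v)}\le\sum_{v\in T,\,|v|=n}\nu[v]\,2^{S(v)-qM(v)+2\sqrt n}\le2^{-n\tau(q)+O(\sqrt n)}.\tag{7.1}$$

For $v\in T$ of length $n$, (6.3) gives $\mu[v]^q\le2^{-qM(v)+O(\sqrt n)}$. When $q<0$ this uses the boundedness of the labels, which gives $M(w)\le M(v)+O(\sqrt n)$ in (6.3). So words of $T$ contribute at most $2^{-n\tau(q)+O(\sqrt n)}$ to $Z_n(\mu,q)$.

Every $t\in J$ satisfies $\tau(q)\le t(q-1)$, by concavity. Hence (6.5) gives
$$Z_j(\kappa,q)=\sum_u\kappa[u]\,\kappa[u]^{q-1}\le2^{-j\tau(q)+O(\sqrt j)}.$$
By this bound, (6.2) and (7.1), the words outside $T$ contribute
$$\sum_{1\le k^2<n}\ \sum_{w\in T,\,|w|=k^2}\omega(w)^q\,Z_{n-k^2-1}(\kappa,q)\le2^{-n\tau(q)+O(\sqrt n)}.$$
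Thus $\tau_\mu(q)\ge\tau(q)$.

**Proof that $\tau_\mu\le\tau$.** Fix a listed point $(a,t)$. Let $i\to\infty$ along the indices with $p_i=(a,t)$, and put $n=i^6$. Consider the words $w\in T$ of length $n$ whose code begins with $0^{i-1}1$. Their total $\nu$-mass is $2^{-i}$.

All their prefixes of length at least $i^2$ have label $(a,t)$. Hence $b(w)=tn+o(n)$ uniformly, and there are $2^{tn+o(n)}$ such words. In particular $\tau_\mu(0)\le-t$.

Suppose $a<\infty$. The shorter prefixes contribute at most $i^4=o(n)$ to $M(w)$, so $M(w)=an+o(n)$. Since $n$ is a square, (6.3) gives $\mu[w]=2^{-an+o(n)}$. Hence $Z_n(\mu,q)\ge2^{(t-qa)n+o(n)}$. By density,
$$\tau_\mu(q)\le qa-t\quad\text{for all }q\in\mathbb R\text{ and all }(a,t)\in\Delta\text{ with }a<\infty .\tag{7.2}$$

Let $q$ be interior to the set where $\tau$ is finite, and let $a\ge0$ be a supergradient of $\tau$ at $q$. Then $t=\tau^*(a)=qa-\tau(q)$ is finite, so $t\in[0,1]$ by admissibility. Now (7.2) gives $\tau_\mu(q)\le\tau(q)$.

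It remains to treat $q\le0$ when $\tau$ is finite only on $[0,\infty)$. The listed point $(\infty,-\tau(0))$ gives $\tau_\mu(0)\le\tau(0)$. In this case $\tau^*$ is nondecreasing, and it is nonnegative on $J$. So $(a,0)\in\Delta$ for all large $a$, and (7.2) gives $\tau_\mu(q)=-\infty$ for $q<0$. ∎

## 8. Homogeneous measures

We prove sufficiency in Theorem 2(b) and (c). Let $\mu_0$ be a measure on $X$ of mass at most $1$, with nowhere dense support $Y$, satisfying (6.6) for some $\alpha\ge0$. We insert a duplicate of $\mu_0$ in each gap, at a scale much finer than the gap, and iterate.

A *gap* is a minimal word $v$ with $[v]\cap Y=\emptyset$. For a word $u$ of length $j\ge1$, let $\hat u=u0^{j^4-j}$. Let $\mathcal W_0$ consist of the empty word, and put
$$\mathcal W_{i+1}=\{\widehat{wv}:w\in\mathcal W_i,\ v\text{ a gap}\},\qquad\mathcal W=\bigcup_i\mathcal W_i .$$
The cylinders of each generation are disjoint, and each is strictly contained in the cylinder of its parent. Define
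$$\mu=\sum_{w\in\mathcal W}2^{-\alpha|w|-\sqrt{|w|}}\,w\mu_0,\qquad G=\bigcap_i\bigcup_{w\in\mathcal W_i}[w].$$

At most $2^j$ words of $\mathcal W$ have length $j^4$. Since $\sum_j2^{j-tj^4}<\infty$ for every $t>0$, we have $\dim G\le0$. The terms with $|w|\ge n^4$ have total mass at most
$$\varepsilon_n=\sum_{j\ge n}2^{j-j^2},$$
which decays faster than any exponential. In particular $\mu$ is finite. There are three kinds of points.

*Points $x\in wY$ with $w\in\mathcal W$.* Let $n>|w|$. Apart from the term indexed by $w$, only descendants of $w$ can charge $[x|n]$. Such a descendant lies in a cylinder $[wv]$ with $v$ a gap. Since $[x|n]$ meets both $wY$ and $[wv]$, we have $|wv|>n$, so the descendant has length at least $n^4$. These terms contribute at most $\varepsilon_n$. Therefore $\mu$ and $w\mu_0$ have the same lower and upper local dimensions at $x$.

*Points $x\in G$.* By (6.6), the term indexed by $w$ gives any cylinder $[u]$ mass at most $2^{-\sqrt{|w|}}\,2^{-\alpha|u|+4\sqrt{|u|}}$. Summing over $w$ gives $h_\mu(x)\ge\alpha$. Infinitely many prefixes $w$ of $x$ lie in $\mathcal W$, and they satisfy $\mu[w]\ge2^{-\alpha|w|-\sqrt{|w|}}\mu_0(X)$. Hence $h_\mu(x)=\alpha$. Infinitely many prefixes have the form $wv$, with $w\in\mathcal W$ and $v$ a gap, and they satisfy $\mu[wv]\le\varepsilon_{|wv|}$. So the upper local dimension at $x$ is $\infty$.

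*Other points.* Such a point lies in a set $[wv]\setminus[\widehat{wv}]$, which is open and has no mass. It is outside the support.

Finally, an open set meeting $\operatorname{supp}\mu$ meets some $wY$. As $Y$ is nowhere dense, the open set then contains a whole cylinder $[wv]$ with $v$ a gap. So it contains a whole duplicate of $Y$.

For (b), take $\mu_0$ from the proof of Theorem 2(a), and $\alpha=\min\operatorname{dom}\sigma$. Each duplicate has spectrum $\sigma$. The set $G$ does not change the spectrum, because $\dim G\le0\le\sigma(\alpha)$. So $\mu$ is homogeneous with spectrum $\sigma$.

For (c), let $\kappa$ be the natural measure for rates that depend only on $|w|$ and equal $0$ and $1$ on alternate blocks of levels. If the blocks grow fast enough, (4.1) shows that $\kappa$ has lower local dimension $0$ and upper local dimension $1$ everywhere on its support. So $\sigma_\kappa^{\lim}\equiv-\infty$, which settles the case of empty domain.

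Otherwise let $\mu_0$ be given by (6.1) with this $\kappa$. Its support is nowhere dense, and $\sigma_{\mu_0}^{\lim}=\sigma$ by (6.4). Apply the construction above with $\alpha=0$, for which (6.6) is trivial. No point of $G$ has a local dimension, so $\mu$ has the required properties. ∎

## 9. Fully supported measures

Let $Q=[0,1]^d$ and $\Omega=(0,1)^d$.

### 9.1 Sufficiency in Theorem 4

**Lemma 9.1.** *Let $N\subset Q$ be a nonempty Lebesgue-null $F_\sigma$ set. There is a measure $\lambda$ with support $Q$ and density at most $1$, such that $h_\lambda=\infty$ on $N$ and $h_\lambda=d$ on $Q\setminus N$.*

*Proof.* Write $N$ as an increasing union of nonempty compact sets $N_k$. Decompose $Q\setminus N_k$ into closed dyadic cubes $R$ with disjoint interiors, forming a locally finite family outside $N_k$. Put
$$a_R=2^{-k}e^{-1/\operatorname{dist}(R,N_k)}.$$
Subdivide $R$ into equal cubes of diameter $\rho<1/k$, so small that their volume $V$ satisfies $a_RV/2\ge\rho^{d+1/k}$. In the interior of each small cube, choose a compact set disjoint from $N$ and of volume at least $V/2$. Let $g_k=a_R$ on these sets, and $g_k=0$ elsewhere. Let $\lambda$ have density $\sum_{k\ge1}g_k\le1$.

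If $x\in Q\setminus N$, then for each $k$ there is $\rho<1/k$ with $\lambda(B(x,\rho))\ge\rho^{d+1/k}$. So $h_\lambda(x)=d$. Such points are dense, so the support is $Q$.

Let $x\in N$. If $x\in N_k$, then $g_k\le2^{-k}e^{-1/r}$ on $B(x,r)$. For each of the finitely many other $k$, $g_k$ vanishes near $x$. So $h_\lambda(x)=\infty$. ∎

Assume (A), (B) and $\sigma(d)=d$. Let $\mu_0$ be the measure from the proof of Theorem 2(a), carried to $Q$ by $\pi$. Its support $Y$ is Lebesgue-null.

For (a), take $\mu_0+\lambda$, with $\lambda$ from Lemma 9.1 for $N=Y$. Its exponent is $h_{\mu_0}$ on $Y$ and $d$ on $Q\setminus Y$.

For (b), note that (6.6) and (3.1) give, for every $\varepsilon>0$,
$$\mu_0(B(x,r))\le C_\varepsilon r^{\alpha-\varepsilon}\qquad(x\in\mathbb R^d,\ 0<r\le1).$$
Take scattered copies $Y_k\subset B_k$ of $Y$ in $\Omega$, with $N$, $G$ and $\rho_k$ as in §5. Let $\mu_k$ be the copy of $\mu_0$ on $Y_k$, multiplied by a positive constant so small that
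$$\mu_k(\mathbb R^d)\le2^{-k}e^{-2/\rho_k},\qquad\mu_k(B(x,r))\le2^{-k}r^{\alpha-1/k}\quad(x\in\mathbb R^d,\ 0<r\le1).$$
Put $\mu=\lambda+\sum_k\mu_k$, with $\lambda$ from Lemma 9.1 for this $N$. Then $\operatorname{supp}\mu=Q$, and the bounds above give $h_\mu\ge\alpha$ everywhere.

If $x\notin B_k$, then $B(x,r)$ misses $Y_k$ for $r<\rho_k/2$. Hence $\mu_k(B(x,r))\le2^{-k}e^{-1/r}$ for all $r$. A point outside $G$ lies in only finitely many $B_k$, and the $Y_k$ are disjoint compact sets. It follows that
$$h_\mu=h_{\mu_k}\text{ on }Y_k,\qquad h_\mu=d\text{ on }Q\setminus(N\cup G).$$
On $G$ we have $\alpha\le h_\mu\le h_\lambda=d$. Since $\dim G\le0$ and $[\alpha,d]\subset\operatorname{dom}\sigma$, we get $\sigma_\mu\le\sigma$. Every open set meeting $Q$ contains some $Y_k$, so $\mu$ is homogeneous with spectrum $\sigma$. ∎

### 9.2 Necessity in Theorem 4

Conditions (A) and (B) were proved in §2. If $\mu$ is homogeneous, §2 also shows that it has a least exponent $\alpha$, which is attained on a dense subset of $Q$. Since $d\in\operatorname{dom}\sigma$, the next lemma completes the proof. It extends the Darboux theorem of [BuS] to all dimensions and to measures with atoms. The use of a maximal inequality follows [BuS].

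**Lemma 9.2.** *Let $\operatorname{supp}\mu=Q$ and $0<\beta<d$. If $\{h_\mu<\beta\}$ is dense in $Q$, then $h_\mu$ takes the value $\beta$.*

*Proof.* Put $F(x,r)=r^{-\beta}\mu(B(x,r))$. Call $x\in\Omega$ *good* if $F(x,r)\to0$ as $r\to0$. Lebesgue-almost every point of $\Omega$ is good.

Apply the Hardy–Littlewood weak-type inequality to the restriction of $\mu$ to $B(y,2R)$. It gives $C_0=C_0(d)\ge1$ such that every ball $B(y,R)\subset\Omega$ contains a good point $x'$ with
$$\mu(B(x',r))\le C_0\,\mu(B(y,2R))\,(r/R)^d\qquad(0<r\le R).\tag{9.1}$$
Choose $C>2^\beta C_0$ so large that
$$E=\{x\text{ good}:\ \sup_{r>0}F(x,r)<C\}$$
is nonempty.

Let $x\in E$, and choose $r_0$ with $F(x,r)<2^{-\beta}$ for $r\le2r_0$. Take $y$ with $h_\mu(y)<\beta$ and $\delta=|x-y|$ small; in particular $\delta\le r_0/2$ and $B(y,\delta)\subset\Omega$. Note that $y\ne x$, since $x$ is good.

For $\delta\le r\le r_0$ we have $F(y,r)\le2^\beta F(x,2r)<1$. On the other hand, $F(y,r)\ge1$ for arbitrarily small $r$. By upper semicontinuity there is a largest $R\le r_0$ with $F(y,R)\ge1$, and $R<\delta$. In particular $F(y,2R)<1$. Take $x'\in B(y,R)$ as in (9.1). Then:

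- for $r\le R$, we have $F(x',r)\le2^\beta C_0$;
- for $R\le r\le r_0/2$, we have $F(x',r)\le2^\beta F(y,2r)\le2^\beta$;
- for $r\ge r_0/2$, we have $F(x',r)\le(1+4\delta/r_0)^\beta\sup_{t>0}F(x,t)$.

So $x'\in E$ if $\delta$ is small enough. Moreover $|x'-x|\le2\delta$, and every $z\in B(x',R)$ satisfies $B(z,3R)\supset B(y,R)$, hence $F(z,3R)\ge3^{-\beta}$.

Thus, for every $k$, the set of $z\in\overline E$ with $F(z,r)\ge3^{-\beta}$ for some $r<1/k$ contains a dense open subset of $\overline E$. By Baire's theorem some $z\in\overline E$ lies in all these sets, so $h_\mu(z)\le\beta$. Approximating $z$ by points of $E$ gives $F(z,r)\le2^\beta C$ for all $r$. Hence $h_\mu(z)=\beta$. ∎
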